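\documentclass[11pt,oneside]{amsart}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\reals}{\mathbb{R}}
\newcommand{\integers}{\mathbb{Z}}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\Q}{\mathcal{Q}}

\title[Peeling and affine curve shortening flow]{Grid peeling, homotopic curve shortening and the affine curve shortening flow}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper we prove that two discrete processes converge to affine curve shortening flow. The first is grid peeling, which repeatedly deletes the vertices of the convex hull of a set of lattice points. We show that it follows the flow from every convex initial curve, as conjectured by Eppstein, Har-Peled and Nivasch. The second is homotopic curve shortening, which extends peeling to closed curves that need not be convex or embedded. For both lattice and random obstacles we show that it follows the flow in the Fr\'echet distance, as conjectured by Avvakumov and Nivasch, for as long as the flow has no singularity. Barriers confine the discrete curve to a thin neighbourhood of the flow. Convergence as curves then follows because a local form of Lauer's $r$-multiplicity does not increase along the discrete process.
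\end{abstract}

\maketitle

\section{Introduction}

A family $\gamma_t$ of plane curves moves by affine curve shortening flow (ACSF) if
\begin{equation}\label{acsf}
\Big\langle\frac{\partial\gamma}{\partial t},\vec n\Big\rangle=\kappa^{1/3},
\end{equation}
where $\kappa$ is the curvature with respect to the unit normal $\vec n$, and the cube root is the real one. For a graph $\eta=u(\xi,t)$ this reads $u_t=(u_{\xi\xi})^{1/3}$. The flow commutes with area-preserving affine maps, and a dilation by $\lambda$ multiplies times by $\lambda^{4/3}$.

Sapiro and Tannenbaum~\cite{ST} showed that a smooth strictly convex curve shrinks to a point. Andrews~\cite{An} showed that the flow can be started from the boundary of any convex body, and Angenent, Sapiro and Tannenbaum~\cite{AST} proved that a smooth embedded curve has a classical evolution which lasts until the curve shrinks to a point.

ACSF also arises in discrete geometry. Given a discrete set $P\subset\reals^2$ and a closed convex set $K$, let $K^P_0$ be the convex hull of $K\cap P$, and let $K^P_{j+1}$ be the convex hull of those points of $P\cap K^P_j$ which are not vertices of $K^P_j$. The sets $K^P_j$ are the \emph{layers} of $K$, and the passage from one to the next is called \emph{peeling}. Each layer is an increasing function of $K$.

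Har-Peled and Lidick\'y~\cite{HL} proved that the $n\times n$ grid has $\Theta(n^{4/3})$ layers. Eppstein, Har-Peled and Nivasch~\cite{EHN} conjectured that there is a constant $c\approx1.6$ such that, for every convex initial curve, $ctn^{4/3}$ peeling steps in the grid of spacing $1/n$ approximate ACSF for time $t$. Rote, R\"uber and Saghafian~\cite{RRS} proved this for parabolas with a vertical axis, and found that the constant is
$$
c_g=\left(\frac{\pi^2}{2\zeta(3)}\right)^{1/3}=1.6012\ldots
$$
To our knowledge this was the strongest result on the conjecture. For random points the corresponding statement is a theorem of Calder and Smart~\cite{CS}, with another constant $c_r>0$. We work in both settings:

\smallskip
(G) $U=\reals^2$, $P_n=n^{-1}\integers^2$ and $c=c_g$.

(R) $U$ is a bounded convex open set, $P_n$ consists of the first $\lfloor |U|n^2\rfloor$ terms of a sequence of independent uniform points in $U$, and $c=c_r$.
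\smallskip

In either case one step represents the time $h_n=(cn^{4/3})^{-1}$. Our first result is the conjecture of~\cite{EHN}.

\begin{thm}\label{peeling}
Let $K$ be a compact convex set with nonempty interior. Let $K_t$ be its evolution by ACSF and $T$ its extinction time. In setting {\rm(G)},
\newline\indent (1) for $0\le t<T$ the layer $K^{P_n}_{\lfloor t/h_n\rfloor}$ converges to $K_t$ in the Hausdorff distance, and
\newline\indent (2) the number of nonempty layers is $(c_gT+o(1))n^{4/3}$.
\end{thm}

For example, the points of $\integers^2$ in a disk of radius $n$ form $(\frac34c_g+o(1))n^{4/3}$ layers.

Avvakumov and Nivasch~\cite{AN} extended peeling to arbitrary closed curves. Call the points of $P$ \emph{obstacles}, and call a closed polygon with its corners in $P$ a \emph{$P$-curve}. A visit of a $P$-curve $\Gamma$ to an obstacle is a \emph{nail} if $\Gamma$ goes straight through. One step of \emph{homotopic curve shortening} (HCS) has two parts. First every corner is cut off by a very short segment, giving a polygon $\Gamma^-$. Then $\Gamma^-$ is \emph{tightened}: it is replaced by the shortest curve $\Gamma'$ homotopic to it in $\reals^2\setminus P$, with the nails held fixed. See $\S$\ref{tight_section} for the precise meaning. For convex curves this is peeling.

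It is conjectured in~\cite{AN} that for piecewise smooth initial curves HCS converges to ACSF, both for the grid and for random obstacles. Convergence is meant in the Fr\'echet distance $d_F$, the infimum of the uniform distance over orientation-preserving reparametrizations. We know of no earlier result for a non-convex curve. We use the following class of solutions, which allows self-intersections and initial corners.

\begin{defn}\label{solution}
A \emph{solution} on $[0,T]$ is a continuous map $\gamma:\mathbb{S}^1\times[0,T]\to\reals^2$, together with a finite and possibly empty set of points $(s_i,0)$ called \emph{corners}, such that
\newline\indent (1) for $t>0$ the derivatives $\partial_s\gamma$, $\partial_s^2\gamma$ and $\partial_t\gamma$ are continuous and \eqref{acsf} holds,
\newline\indent (2) outside any neighbourhood of the corners, $\partial_s\gamma$ is continuous and nonzero up to $t=0$, and $\kappa$ is bounded, and
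\newline\indent (3) near each corner the curves $\gamma_t$ are graphs of uniformly bounded slope in some Cartesian coordinates, and the slope of $\gamma_0$ has two distinct one-sided limits there.
\end{defn}

\begin{thm}\label{main}
Let $\gamma$ be a solution on $[0,T]$ with image in $U$. Let $\Gamma^n_0$ be $P_n$-curves with $d_F(\Gamma^n_0,\gamma_0)\to0$, and let $\Gamma^n_m$ be the result of $m$ steps of HCS. Then in setting {\rm(G)}, and almost surely in setting {\rm(R)},
$$
\lim_{n\to\infty}\ \max_{0\le m\le T/h_n}d_F\big(\Gamma^n_m,\gamma_{mh_n}\big)=0 .
$$
The hypothesis on $\Gamma^n_0$ holds if it is obtained by tightening $\gamma_0$, after a perturbation of size $o(1)$ should $\gamma_0$ meet $P_n$.
\end{thm}

The theorem takes the solution as given. For a smooth embedded curve it is supplied by~\cite{AST} for every $T$ less than the extinction time, so the conjectures of~\cite{AN} hold for the whole life of such a curve. A curve with self-intersections may form a cusp in finite time. We prove nothing after that time, or for initial curves with cusps, and we obtain no rate of convergence.

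\subsection{Convergence as curves using $r$-multiplicity}

For a non-convex curve the state of HCS is a homotopy class rather than a set of points. Barriers can show that $\Gamma^n_m$ lies near $\gamma_{mh_n}$, but they leave open the possibility that it runs back and forth along $\gamma_{mh_n}$, and the Fr\'echet distance detects this.

To exclude such behaviour we use an idea of Lauer~\cite{L}. His $r$-multiplicity counts the crossings of a strip of width $r$ by a curve. Unlike the number of intersections with a line, it is controlled under uniform convergence. In~\cite[$\S$10]{L} its monotonicity under curve shortening flow is used to rule out backtracking as the flow approaches a Jordan curve.

We count crossings of strips in an immersed annulus foliated by straight segments, which keeps the different branches of $\gamma_t$ apart. Theorem~\ref{monotone} says that this count does not increase under HCS. It is related to the results on intersection numbers in~\cite{AN}. The count is initially $1$ for every fixed strip and large $n$, and so it remains $1$.

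\subsection{Outline of the proof of Theorem~\ref{main}}

Although tightening is a global operation, it cannot leave a region whose boundary is reflex only at obstacles. This allows us to compare HCS with the peeling of a convex set inside an arbitrarily small window. By~\cite{RRS} and~\cite{CS} we know how parabolas and ellipses peel, and these curves realize every tangent line and every nonzero curvature. It follows that the set $X$ of limit points of the discrete curves satisfies a maximum principle.

This passage from monotonicity and consistency to convergence follows Barles and Souganidis~\cite{BS}, in the set-theoretic language of Ilmanen~\cite{I}. We then show that $X$ lies on $\gamma$ by maximizing a weighted distance to $\gamma_t$, a standard device (see~\cite{ESS}). The distance fails near a corner, and there we replace it by a function built from an affine symmetry of the flow.

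\subsection{Outline of sections}

Tightening is studied in $\S$\ref{tight_section} and the multiplicity in $\S$\ref{mult_section}. In $\S$\ref{barrier_section} we compare HCS with peeling, and in $\S$\ref{limit_section} we derive the maximum principle for $X$. The modified distance is constructed in $\S$\ref{distance_section}. Theorem~\ref{main} is proved in $\S$\ref{convergence_section} and Theorem~\ref{peeling} in $\S$\ref{convex_section}.


\section{Tightening}\label{tight_section}

In this section we describe tightening in terms of geodesics, and identify regions which a tightened curve cannot leave. The use of the universal cover and of a sleeve of triangles goes back at least to Hershberger and Snoeyink~\cite{HS}.

Let $P$ be finite or a lattice. Let $A$ be an annulus with a local homeomorphism $\pi:A\to\reals^2$, and give $A$ the flat metric pulled back by $\pi$. The points of $\pi^{-1}(P)$ are the obstacles of $A$.

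\begin{defn}
A \emph{cage} is a finite union $N\subset A$ of closed triangles, segments and points which is locally convex at each of its points that is not an obstacle.
\end{defn}

Choose a component of the complement of the obstacles in $N$, and let $\widetilde N$ be the metric completion of its universal cover. The completion adds points lying over obstacles. Triangulate $N$ so that the obstacles are vertices. Then $\widetilde N$ is a simply connected Euclidean simplicial complex with finitely many isometry types of simplices. The link of an added point is a point, an interval or a line, and the link of any other point is a subset of the unit circle.

We need three standard facts about such a complex. It is a complete CAT(0) space, and local geodesics in it are geodesics~\cite[I.7, II.1, II.5]{BH}. Each simplicial isometry either fixes a point or translates a geodesic line, called an axis~\cite{Br}. The same construction and facts apply with $\reals^2$ in place of $N$, and we denote the resulting space by $\Sigma$.

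Let $C$ be a closed polygon in the plane which meets $P$ only at finitely many visits, its nails. If there are nails, they divide $C$ into \emph{pieces}. We lift each piece to $\Sigma$, replace it by the geodesic with the same endpoints, and project back to the plane.

If there are no nails, a lift of $C$ is invariant under a deck transformation $g$. If $g$ fixes a point then $C$ collapses. Otherwise we replace the lift by the axis of $g$. The axis is unique, since two axes would bound a flat strip, and an axis in the interior of the strip would project to a closed straight line in the plane.

The result $C'$ is the tightening of $C$, and it is a $P$-curve. In a step of HCS it does not depend on the size of the cuts, provided they are small enough. We may therefore take them as small as we please.

\begin{lem}\label{cage}
Let $C$ be a closed polygon in a cage $N$, which is not null-homotopic in $A$ and meets obstacles only at its nails. Then the tightening of $\pi(C)$ has a lift $C'\subset N$ homotopic to $C$. In $\widetilde N$, each piece of $C'$ lifts to the geodesic with the same endpoints as the corresponding piece of $C$. If there are no nails, $C'$ lifts to an axis of the deck transformation determined by $C$.
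\end{lem}

\proof The map $\pi$ lifts to a map $\widetilde N\to\Sigma$, and this is locally an isometric embedding. Away from the added points the reason is that $N$ is locally convex. At an added point the link is identified with a connected subset of the link in $\Sigma$, which is a line, and the cone over such a subset is convex in the cone over the line.

Geodesics of $\widetilde N$ therefore map to local geodesics of $\Sigma$, and so to geodesics. This proves the lemma when there are nails. Otherwise, the deck transformation of $\widetilde N$ determined by $C$ fixes no point, because $C$ is not null-homotopic in $A$. It thus has an axis, and the image of this axis is the axis in $\Sigma$.\qed

\smallskip

From now on we use the same letter for a curve and its lift to $A$. In setting (R) we discard the null event that some open disk in $U$ misses $P_n$ for infinitely many $n$.

Fix a Delaunay triangulation of $P_n$. Its circumscribed disks have no obstacle in their interior. So for large $n$ its triangles cover any given compact subset of $U$, and the diameters of those which meet the subset tend to $0$. Suppose that $\pi(A)\subset U$, and let $C$ be a polygon in a fixed compact subset of $A$. For large $n$ define the \emph{sleeve} $N(C)$ to be the union of the lifted closed triangles which meet $C$.

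\begin{cor}\label{sleeve}
Let $\Gamma$ be a $P_n$-curve in a fixed compact subset of $A$ which is not null-homotopic. For large $n$, $\Gamma'$ has a homotopic lift in $N(\Gamma)$. In particular $\Gamma'$ lies in a neighbourhood of $\Gamma$ of radius $o(1)$, uniformly in $\Gamma$.
\end{cor}

\proof Near a point which is not a vertex, the sleeve is a disk or a half-disk, so it is a cage. It contains every triangle at each corner of $\Gamma$, and hence it contains $\Gamma^-$. Apply Lemma~\ref{cage}.\qed


\section{$r$-multiplicity}\label{mult_section}

In this section we define the local form of the $r$-multiplicity and prove that it is monotone.

\begin{defn}
A \emph{collar} is an annulus $A=(\reals/\integers)\times(-\ell,\ell)$ with a local homeomorphism $\pi:A\to U$ of the form $\pi(x,y)=p(x)+y\,e(x)$, where $|e|=1$. The straight segments $\{x=\mathrm{const}\}$ are its \emph{crosscuts}.
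\end{defn}

\begin{lem}\label{collar}
Let $\gamma$ be a solution in $U$ and let $t_*\in[0,T]$. There is a collar in which, for $t$ near $t_*$, the curve $\gamma_t$ lifts to a graph $y=w(x,t)$ traversed in the direction of increasing $x$, with $w$ continuous.
\end{lem}

\proof Let $p$ be a constant speed parametrization of $\gamma_{t_*}$. Choose a smooth unit vector field $e(x)$ such that $\det(p',e)$ is bounded below by a positive constant. If $t_*=0$, take $e$ to be constant near each corner, and vertical in the coordinates of Definition~\ref{solution}(3).

If $\ell$ is small, then $\det\big(\pi(x,y)-\pi(x',y'),e(x)\big)>0$ whenever $x-x'$ is small and positive. So $\pi$ is locally injective, and it is a local homeomorphism by invariance of domain. For $t$ near $t_*$ the curve $\gamma_t$ is uniformly close to $\gamma_{t_*}$, and so it lifts to $A$. By Definition~\ref{solution}(2) and (3), $x$ increases strictly along the lift.\qed

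\smallskip

Let $C$ be a closed curve which winds once around a collar in the positive direction. Its lift to the universal cover is a path $\widehat C:\reals\to\reals\times(-\ell,\ell)$ along which $x$ runs from $-\infty$ to $\infty$.

\begin{defn}[Multiplicity]
For $a<b$, let $M_{a,b}(C)$ be the largest $k$ for which there are $s_0<\dots<s_k$ such that $x(\widehat C(s_i))$ is alternately $a$ and $b$.
\end{defn}

This is the $r$-multiplicity of~\cite{L}, with the strip about a line replaced by the strip between two crosscuts. It equals $1$ exactly when $\widehat C$ does not return to $x=a$ after reaching $x=b$. Call $a$ \emph{regular} if the crosscut $x=a$ contains no obstacle for any $n$. All but countably many values are regular.

\begin{thm}\label{monotone}
Let $a<b$ be regular, and consider curves in a fixed compact subset of a collar which wind once around it. For large $n$,
\newline\indent (1) $M_{a,b}(C')\le M_{a,b}(C)$ if $C'$ is the tightening of a polygon $C$, and
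\newline\indent (2) $M_{a,b}(\Gamma')\le M_{a,b}(\Gamma)$ if $\Gamma'$ is obtained from $\Gamma$ by a step of HCS.
\end{thm}

\proof (1) We apply Lemma~\ref{cage} with $N=N(C)$. Choose $M_{a,b}(C')+1$ points in order along $\widehat{C'}$, lying alternately on $x=a$ and $x=b$. It is enough to show that $\widehat C$ meets these two crosscuts in the same order. The paths $\widehat C$ and $\widehat{C'}$ pass through the same nails, none of which lies on either crosscut. So we may treat one piece at a time, or the whole curve if there are no nails.

Lift the piece of $C'$ to a geodesic $G\subset\widetilde N$, and lift the function $x$ to $\widetilde N$. Each of the chosen points of $G$ lies on a component $\sigma_i$ of $\{x=a\}\cup\{x=b\}$. This component is a straight segment which avoids the added points and has both ends on the boundary of $\widetilde N$. It is convex, and it separates $\widetilde N$ since $\widetilde N$ is simply connected.

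The edges of $C'$ end at obstacles, so $G$ is transverse to $\sigma_i$. By convexity $G$ crosses $\sigma_i$ exactly once. Hence the $\sigma_i$ are disjoint, and each one separates the beginning of $G$ from all later $\sigma_j$ and from the end of $G$.

If there are nails, the lift of the piece of $C$ has the same endpoints as $G$. If there are none, the lift of $C$ stays within a bounded distance of $G$, so the compact sets $\sigma_i$ separate its two ends in the same way. In both cases it meets every $\sigma_i$, and the times at which it first does so increase with $i$. This proves (1).

(2) Since the crosscuts are straight, $x$ is monotone along any short segment. So cutting a corner replaces an arc by one with the same endpoints along which $x$ is monotone, and this cannot increase $M_{a,b}$. Thus $M_{a,b}(\Gamma^-)\le M_{a,b}(\Gamma)$, and (2) follows from (1).\qed

\smallskip

The next lemma is the form in which we use the argument of~\cite[$\S$10]{L}.

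\begin{lem}\label{frechet}
Let $C_n$ wind once around a collar, and let $y=w(x)$ be a continuous graph. Suppose that $\max_{C_n}|y-w(x)|\to0$, and that for each pair of regular values $a<b$ we have $M_{a,b}(C_n)=1$ for large $n$. Then $C_n$ converges to the graph in the Fr\'echet distance.
\end{lem}

\proof Given $\epsilon>0$, choose an increasing sequence of regular values $a_i$, $i\in\integers$, which is invariant under adding $1$ and has gaps less than $\epsilon$. For large $n$ we have $M_{a_{i-1},a_i}(C_n)=1$ for all $i$. Let $s_i$ be the first time that $\widehat C_n$ reaches $x=a_i$. Then $a_{i-1}<x\le a_{i+1}$ along $\widehat C_n([s_i,s_{i+1}])$. Match this arc with the part of the graph over $[a_i,a_{i+1}]$. The $x$-coordinates of matched points differ by less than $2\epsilon$, and the result follows from the continuity of $w$ and $\pi$.\qed


\section{Barriers}\label{barrier_section}

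In this section we recall the known cases of the convergence of peeling, and show that the layers of a convex set act as local barriers for HCS.

We say that closed convex sets $K^n$ \emph{converge locally} to $K$ if every compact subset of $\inte K$ eventually lies in $\inte K^n$, and every compact set disjoint from $K$ is eventually disjoint from $K^n$. Under ACSF a parabola translates along its axis and an ellipse shrinks homothetically.

\begin{thm}[Rote, R\"uber and Saghafian~\cite{RRS}]\label{rrs}
Let $K=\{\eta\ge\frac a2\xi^2+b\xi+b'\}$ with $a>0$, and let $t>0$. After $\lfloor c_gtn^{4/3}\rfloor$ peeling steps in $n^{-1}\integers^2$, the vertical distance between the boundary of the layer and the parabola $\partial K+(0,a^{1/3}t)$ tends to $0$ as $n\to\infty$.
\end{thm}

The following is the case of a uniform density on an ellipse in the main theorem of~\cite{CS}.

\begin{thm}[Calder and Smart~\cite{CS}]\label{cs}
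There is a constant $c_r>0$ with the following property. Let $E$ be a closed elliptical region with evolution $E_t$, and let $Y_1,Y_2,\ldots$ be independent uniform points in $E$. Almost surely, whenever $k\to\infty$ and $j\,c_r^{-1}(k/|E|)^{-2/3}$ converges to a time $t$ less than the extinction time, the $j$-th layer of $\{Y_1,\dots,Y_k\}$ converges to $E_t$.
\end{thm}

In setting (G), a \emph{model} is the convex region bounded by a parabola whose axis is horizontal or vertical. In setting (R), a model is a closed elliptical region contained in $U$. In both settings, a small translate of a model is a model, and so is its evolution for a short positive or negative time.

Moreover, for every point of $U$, every choice of inward normal and every positive curvature, some model has these data at that point. In (G) one takes the axis transverse to the tangent line. In (R) one takes semiaxes $a$ along the tangent and $\kappa a^2$ along the normal, with $a$ small.

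\begin{prop}\label{models}
In setting {\rm(G)}, and almost surely in setting {\rm(R)}, the following holds for every model $K$. If $j_nh_n$ converges to a time $t$ less than the extinction time, then $K^{P_n}_{j_n}$ converges locally to $K_t$.
\end{prop}

\proof In (G) this follows from Theorem~\ref{rrs}, the symmetries of $\integers^2$ and the fact that the layers are nested. In (R), the sample points which fall in a given ellipse are independent and uniform there, and their number is asymptotic to $n^2$ times its area. So Theorem~\ref{cs} gives the statement almost surely for a countable dense family of ellipses. Any other ellipse lies between two nearby members of the family, and layers are monotone.\qed

\smallskip

In setting (R) we now discard the null event on which this fails. The rest of the argument is deterministic. The layers of a model are closed convex polygonal regions, with finitely many vertices in any bounded set.

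A \emph{window} is a closed round disk $W\subset A$ which $\pi$ embeds. We identify it with its image in the plane.

\begin{lem}\label{step}
Let $K$ and $K'$ be successive layers, both with nonempty interior. Let $(D,D')$ be either $(K,K')$ or the closures of their complements. Let $\Gamma$ be as in Corollary~\ref{sleeve}, and let $W$ be a window such that $N(\Gamma)\cap\partial W$ is disjoint from $D\cup D'$. Then
$$
\Gamma\cap W\cap\inte D=\emptyset\quad\Longrightarrow\quad\Gamma'\cap W\cap\inte D'=\emptyset .
$$
\end{lem}

\proof Write $N=N(\Gamma)$.

\emph{Case 1: $D=K$.} We first check that $\Gamma^-$ avoids $W\cap\inte K'$. Let $q$ be a corner of $\Gamma$. If $q\notin W\cap K'$, a small cut at $q$ misses $W\cap K'$. If $q\in W\cap K'$, then $q\in\inte W$, and $q$ is a boundary point of $K$ which is not a vertex. Near $q$ the complement of $\inte K$ is then a half-plane. It contains $\Gamma$ near $q$, and so it contains the cut.

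Let $N'=N\setminus(W\cap\inte K')$. Near $\partial W$ and outside $W$ this set agrees with $N$. The complement of $\inte K'$ is locally convex except at the vertices of $K'$, which are obstacles. So $N'$ is a cage containing $\Gamma^-$, and Lemma~\ref{cage} gives $\Gamma'\subset N'$.

\emph{Case 2: $D$ is the closure of the complement of $K$.} Now $\Gamma\cap W\subset K$ and $N\cap\partial W\subset\inte K'$. We use the following remark twice: if a segment lies in $N$, then each component of its intersection with $W$ is a segment, whose ends are either ends of the original segment or points of $\inte K'$.

By the remark and the convexity of $K$, we have $\Gamma^-\cap W\subset K$. The curve $\Gamma$ cannot go straight through a vertex of $K$ in $W$, so $\Gamma^-$ avoids all such vertices. Cutting small triangles off $K$ at these vertices therefore gives a convex polygonal region $K^*$ which contains $K'$ and $\Gamma^-\cap W$. Every obstacle in $K^*\cap W$ belongs to $K'$.

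The set $N\setminus(W\setminus K^*)$ agrees with $N\cap K^*$ in $\inte W$, and with $N$ near $\partial W$ and outside $W$. So it is a cage containing $\Gamma^-$, and Lemma~\ref{cage} gives $\Gamma'\cap W\subset K^*$. The corners of $\Gamma'$ are obstacles, so those in $W$ belong to $K'$. By the remark and the convexity of $K'$, we conclude that $\Gamma'\cap W\subset K'$.\qed


\section{The limit set}\label{limit_section}

In this section we pass to the limit in Lemma~\ref{step}.

Suppose that $\gamma_t$ lifts to the graph $y=w(x,t)$ in a collar $A$ for $0\le t\le\tau$, and set $w(x,t)=w(x,\tau)$ for $t>\tau$. Fix $\delta>0$ small enough that
$$
V=\{(x,y,t):0\le t\le\tau,\ |y-w(x,t)|\le\delta\}
$$
is a compact subset of $A\times[0,\tau]$. Let $d_F(\Gamma^n_0,\gamma_0)\to0$, so that for large $n$ the curve $\Gamma^n_0$ has a lift uniformly close to that of $\gamma_0$. Let $k_n$ be integers with $k_nh_n\to\tau$.

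We lift the curves $\Gamma^n_m$ one after another using Corollary~\ref{sleeve}. We stop at the first index $m=k_n'$ for which
$$
\max_{\Gamma^n_m}|y-w(x,mh_n)|>\delta/2,
$$
or at $k_n'=k_n$ if there is no earlier such index. Define $X$ to be the set of all subsequential limits of points $(z_n,m_nh_n)$ with $z_n\in\Gamma^n_{m_n}$ and $m_n\le k_n'$. By Corollary~\ref{sleeve}, $X$ is a compact subset of $V$. Write $X_t$ for its slice at time $t$.

\begin{lem}\label{avoid}
Let $0\le t_1\le t_0\le\tau$. Let $K_t$, $t\ge t_1$, be the evolution of a model, which survives beyond time $t_0$. Let $D_t$ be either $K_t$ or the closure of its complement, and let $W$ be a window. Suppose that
\newline\indent (1) $X_t\cap\partial W\cap D_t=\emptyset$ for $t_1\le t\le t_0$, and
\newline\indent (2) either $X_{t_1}\cap W\cap D_{t_1}=\emptyset$, or $t_1=0$ and $\gamma_0\cap W\cap D_0=\emptyset$.
\newline Then $X_{t_0}\cap\inte W\cap\inte D_{t_0}=\emptyset$.
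\end{lem}

\proof Let $z_0\in X_{t_0}\cap\inte W$, and pass to a subsequence along which $z_n\in\Gamma^n_{m_n}$ converges to $z_0$, with $m_n\le k_n'$ and $m_nh_n\to t_0$. If $t_0=t_1>0$ there is nothing to prove. Otherwise $j_n=\lfloor t_1/h_n\rfloor\le m_n$ for large $n$.

For $m\ge j_n$ let $D^n_m$ be the $(m-j_n)$-th layer of $K_{t_1}$, or the closure of its complement, as appropriate. For large $n$ we have
$$
\Gamma^n_{j_n}\cap W\cap D^n_{j_n}=\emptyset,\qquad
N(\Gamma^n_m)\cap\partial W\cap(D^n_m\cup D^n_{m+1})=\emptyset\quad(j_n\le m<m_n).
$$
Indeed, if either failed infinitely often, then Proposition~\ref{models} and Corollary~\ref{sleeve} would give a limit point contradicting (2) or (1). Lemma~\ref{step} and induction on $m$ now give $z_n\notin\inte D^n_{m_n}$. By Proposition~\ref{models} again, $z_0\notin\inte D_{t_0}$.\qed

\begin{lem}\label{initial}
$X_0\subset\gamma_0$.
\end{lem}

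\proof Suppose not. A point of $X_0$ which maximizes $|y-w(x,0)|$ lies off $\gamma_0$ and is a limit of points of $A\setminus X_0$. Choose one of these points very close to it, and let $z_0$ be a nearest point of $X_0$. Then $z_0\notin\gamma_0$, and $z_0$ lies on the boundary of an open disk disjoint from $X_0$.

Let $K$ be a model which is tangent to this disk at $z_0$ from the inside and has larger curvature there. Choose a window $W$ centred at $z_0$ and disjoint from $\gamma_0$, such that $K\cap W\cap X_0=\{z_0\}$. After a small translation of $K$ we have $z_0\in\inte K$, while $K\cap\partial W\cap X_0$ is still empty. This contradicts Lemma~\ref{avoid} with $t_1=t_0=0$.\qed

\smallskip

Say that $F(z,t)$ is of class $C^{2,1}$ if $F$, $F_t$, $\nabla F$ and $\nabla^2F$ are continuous. Where $\nabla F\ne0$, let $\theta$ be a unit vector perpendicular to $\nabla F$, and define
$$
\Q F=F_t-|\nabla F|^{2/3}\big(\nabla^2F(\theta,\theta)\big)^{1/3}.
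$$
The level curves of $F$ move by ACSF exactly when $\Q F=0$.

\begin{prop}\label{touch}
Let $F$ be of class $C^{2,1}$ near $(z_0,t_0)\in X$, with $t_0>0$ and $\nabla F(z_0,t_0)\neq0$. If the restriction of $F$ to $X$ has a local maximum at $(z_0,t_0)$, then $\Q F(z_0,t_0)\ge0$.
\end{prop}

\proof Put $k=\nabla^2F(\theta,\theta)/|\nabla F|$ and $v=F_t/|\nabla F|$ at $(z_0,t_0)$, and suppose that $v<k^{1/3}$. Take Cartesian coordinates $(\xi,\eta)$ centred at $z_0$, with $\nabla F$ in the direction of increasing $\eta$. Near $(z_0,t_0)$ the set $X$ lies in $\{\eta\le f(\xi,t)\}$, where the graph of $f$ is the level set of $F$, and
$$
f=-\tfrac12k\xi^2-v(t-t_0)+o(\xi^2+|t-t_0|).
$$

Choose $k'\ne0$ with $v^3<k'<k$. There is an evolving model $K_t$, defined for $t$ near $t_0$, whose boundary near $z_0$ is the graph of a function
$$
g=-\tfrac12k'\xi^2-(k')^{1/3}(t-t_0)+o(\xi^2+|t-t_0|).
$$
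Let $D_t$ be $K_t$ if $k'<0$, and the closure of its complement if $k'>0$. In both cases $D_t=\{\eta\ge g\}$ near $z_0$. We have
$$
g-f=\tfrac12(k-k')\xi^2+\big((k')^{1/3}-v\big)(t_0-t)+o(\xi^2+|t-t_0|),
$$
and both coefficients are positive.

So there are a window $W$ centred at $z_0$ and a time $0<t_1<t_0$ such that, in $W\times[t_1,t_0]$, the sets $X_t$ and $D_t$ meet only at $(z_0,t_0)$. By compactness, hypotheses (1) and (2) of Lemma~\ref{avoid} still hold after the whole family $K_t$ is translated slightly in the direction of decreasing $\eta$. But then $z_0\in\inte D_{t_0}$, a contradiction.\qed


\section{Constructing the distance function}\label{distance_section}

In this section we construct the function to which Proposition~\ref{touch} will be applied. We keep the notation of the previous section.

\begin{prop}\label{gauge}
After decreasing $\delta$, and also $\tau$ if $\gamma$ has corners, there is a continuous function $\Phi\ge0$ on $V$ such that
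\newline\indent (1) $\Phi(z,t)=0$ exactly when $z\in\gamma_t$, and
\newline\indent (2) near each point of $V$ at which $t>0$ and $\Phi>0$, there is a $C^{2,1}$ function $\varphi$ with $\nabla\varphi\ne0$ and $\Q\varphi\le0$, such that $\varphi\le\Phi$ with equality at the point.
\end{prop}

\proof First suppose that there are no corners. Let $d(z,t)$ be the distance in $A$ from $z$ to $\gamma_t$. The lifted curves are embedded and have bounded curvature. So if $\delta$ is small, each point of $V$ has a unique nearest point on $\gamma_t$, and $d$ is of class $C^{2,1}$ where $d>0$ and $t>0$.

Let $\kappa$ be the curvature at the nearest point, taken to be positive if $\gamma_t$ curves away from $z$. Then
$$
|\nabla d|=1,\qquad d_t=\kappa^{1/3},\qquad\nabla^2d(\theta,\theta)=\frac{\kappa}{1+\kappa d}.
$$
We may assume $|\kappa d|\le\frac12$, so that $|1-(1+\kappa d)^{-1/3}|\le|\kappa d|$. Let $B=\sup|\kappa|^{4/3}$ and $\varphi_0=\frac12e^{-Bt}d$. Then
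$$
2e^{Bt}\Q\varphi_0=\kappa^{1/3}\big(1-(1+\kappa d)^{-1/3}\big)-Bd\le0,
$$
and we take $\Phi=\varphi_0$.

Now suppose that there are corners. The construction is the same at each of them, so we describe it at one. Take Cartesian coordinates centred at the corner in which $\gamma_t$ is the graph $\eta=u(\xi,t)$ over $|\xi|\le r$, with $|u_\xi|\le L$. Let $p_-\ne p_+$ be the one-sided slopes of $\gamma_0$ at $0$, and let $\mu=\frac12(p_-+p_+)$. For a constant $\lambda$ consider the vector field
$$
Z=\big(-\lambda\xi,\ 1+\lambda(\eta-2\mu\xi)\big).
$$
It is affine and divergence free, so its flow takes solutions of ACSF to solutions. Along $\gamma_t$, its component in the direction of the upward unit normal $\nu$ is
$$
Z\cdot\nu=\frac{1+\lambda q}{\sqrt{1+u_\xi^2}},\qquad\text{where}\quad q=u+\xi u_\xi-2\mu\xi .
$$
The function $q$ is continuous, even at $(0,0)$, because $u_\xi$ is bounded. At $t=0$ it equals $(p_+-p_-)|\xi|+o(|\xi|)$.

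Decrease $r$ so that $q(\xi,0)$ has the sign of $p_+-p_-$ for $0<|\xi|\le r$. Choose $\lambda$ with this sign and $|\lambda|$ large, then choose $0<\rho<r/4$ small, and finally decrease $\tau$. In this way we can arrange that for $0\le t\le\tau$,
\begin{equation}\label{zones}
\begin{aligned}
1+\lambda q&>\tfrac12&&\text{for }|\xi|\le r,\\
Z\cdot\nu&<\tfrac32&&\text{for }|\xi|\le2\rho,\\
Z\cdot\nu&>3&&\text{for }r/2\le|\xi|\le r .
\end{aligned}
\end{equation}

By the first inequality, $\eta-u(\xi,t)$ increases at a definite rate along the flow lines of $Z$ near $\gamma_t$. So for small $\delta$ each point $(z,t)\in V$ with $|\xi|\le3r/4$ is obtained from a point of $\gamma_t$ by flowing along $Z$ for a unique small time $\sigma(z,t)$. The function $\sigma$ is continuous, and for $t>0$ it is of class $C^{2,1}$ by the implicit function theorem. Also $Z\cdot\nabla\sigma=1$. Its level curves are images of $\gamma_t$ under fixed area-preserving affine maps. Hence $\varphi_1=|\sigma|$ satisfies $\nabla\varphi_1\ne0$ and $\Q\varphi_1=0$ where $\varphi_1>0$ and $t>0$.

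Let $B$ be the supremum of $|\kappa|^{4/3}$ outside the regions $|\xi|<\rho/2$ at the corners, and decrease $\tau$ so that $e^{-B\tau}>\frac34$. For small $\delta$ the earlier computation applies to $\varphi_0=\frac12e^{-Bt}d$ outside the regions $|\xi|<\rho$, and $\frac38<\varphi_0/d\le\frac12$ there.

On $\rho\le|\xi|\le3r/4$ the slope $u_\xi$ is continuous up to $t=0$. So $\varphi_1/d-(Z\cdot\nu)^{-1}$ tends to $0$ uniformly there as $\delta\to0$. For small $\delta$ it follows from \eqref{zones} that
$$
\varphi_1\ge\varphi_0\ \text{ for }\rho\le|\xi|\le2\rho,\qquad
\varphi_1\le\varphi_0\ \text{ for }r/2\le|\xi|\le3r/4 .
$$
Define $\Phi=\varphi_1$ for $|\xi|\le2\rho$, $\Phi=\max(\varphi_0,\varphi_1)$ for $\rho\le|\xi|\le3r/4$, and $\Phi=\varphi_0$ outside the regions $|\xi|<r/2$. These definitions agree on the overlaps, and $\Phi$ has the required properties.\qed


\section{Convergence of homotopic curve shortening}\label{convergence_section}

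We now combine the maximum principle with the monotonicity of the multiplicity.

\begin{prop}\label{local}
Let $A$, $\tau$ and $\delta$ be as in Proposition~\ref{gauge}. Suppose that $d_F(\Gamma^n_0,\gamma_0)\to0$ and $k_nh_n\to\tau$. Then $d_F(\Gamma^n_{m_n},\gamma_t)\to0$ whenever $m_n\le k_n$ and $m_nh_n\to t$.
\end{prop}

\proof \textbf{Claim:} $\Phi=0$ on $X$.

If not, then for small $\beta>0$ the function $\Phi-\beta t$ has a positive maximum on $X$, say at $(z_0,t_0)$. There $\Phi>0$, and so $t_0>0$ by Lemma~\ref{initial}. Let $\varphi$ be given by Proposition~\ref{gauge}(2). The restriction of $F=\varphi-\beta t$ to $X$ has a local maximum at $(z_0,t_0)$, but $\Q F\le-\beta<0$. This contradicts Proposition~\ref{touch} and proves the claim.

By the claim $X_t\subset\gamma_t$ for all $t$, and hence
$$
\max_{m\le k_n'}\ \max_{\Gamma^n_m}|y-w(x,mh_n)|\to0 .
$$
In particular $k_n'=k_n$ for large $n$.

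Let $a<b$ be regular. Since $x$ increases strictly along $\gamma_0$ and $d_F(\Gamma^n_0,\gamma_0)\to0$, we have $M_{a,b}(\Gamma^n_0)=1$ for large $n$. By Theorem~\ref{monotone}, $M_{a,b}(\Gamma^n_m)=1$ for all $m\le k_n$. The result now follows from Lemma~\ref{frechet}.\qed

\proof[Proof of Theorem~\ref{main}] By Lemma~\ref{collar} and compactness there are times $0=t_0<\dots<t_l=T$ such that Proposition~\ref{gauge} applies on each interval $[t_i,t_{i+1}]$. Only the first interval can contain corners, so only that one needs to be shortened.

Apply Proposition~\ref{local} on these intervals in turn, running from step $\lfloor t_i/h_n\rfloor$ to step $\lfloor t_{i+1}/h_n\rfloor$. The conclusion on one interval is the hypothesis on the next. We obtain $d_F(\Gamma^n_{m_n},\gamma_t)\to0$ whenever $m_nh_n\le T$ and $m_nh_n\to t$. Since $\gamma$ is continuous, this is the uniform convergence in the statement.

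Finally, suppose that $\Gamma^n_0$ is obtained by tightening $\gamma_0$ or a small perturbation of it. Then it is the tightening of a polygon $C_n$ which avoids $P_n$ and satisfies $d_F(C_n,\gamma_0)\to0$. Lift $C_n$ to a collar of $\gamma_0$. By Lemma~\ref{cage} the curve $\Gamma^n_0$ lies in the sleeve of $C_n$. By Theorem~\ref{monotone}(1), for regular $a<b$ we have $M_{a,b}(\Gamma^n_0)=1$ for large $n$. Lemma~\ref{frechet} gives $d_F(\Gamma^n_0,\gamma_0)\to0$.\qed


\section{Convex initial data}\label{convex_section}

In this section we deduce Theorem~\ref{peeling}. Recall from~\cite{An,ST} that the evolution $K_t$ of a convex body is continuous in the Hausdorff distance, has smooth strictly convex boundary for $0<t<T$, and shrinks to a point as $t\to T$. By the maximum principle, a body which starts in the interior of another stays inside it.

We also use the observation of~\cite{AN} that HCS takes the boundary of a layer $K$ to the boundary of the next layer $K'$. Indeed, the cut curve bounds a convex set whose obstacles are those of $K'$, and its nails lie on $\partial K'$. Shrinking it onto $\partial K'$ gives a curve which turns only around obstacles, and so is the tightening. If $K'$ has empty interior, the curve instead degenerates into a segment or collapses.

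\proof[Proof of Theorem~\ref{peeling}] (1) First suppose that $\partial K$ is smooth and strictly convex. The curves $\Gamma^n_0=\partial K^{P_n}_0$ converge to $\partial K$ in the Fr\'echet distance, as one sees by parametrizing radially. By Theorem~\ref{main}, $\Gamma^n_m$ is uniformly close to $\partial K_{mh_n}$ for $mh_n\le t$. In particular it does not degenerate, and so it is the boundary of $K^{P_n}_m$. This proves (1) in the smooth case.

In general, place the origin in the interior of $K$, and take $\lambda>1$ with $\lambda^{4/3}t<T$. Choose a smooth strictly convex body $H$ with $H\subset\inte K$ and $K\subset\inte(\lambda H)$. The layers of $K$ lie between those of $H$ and $\lambda H$. By the smooth case, every limit of $K^{P_n}_{\lfloor t/h_n\rfloor}$ lies between $H_t$ and $(\lambda H)_t$. Comparison and scaling give
$$
\lambda^{-1}K_{\lambda^{4/3}t}\subset H_t\qquad\text{and}\qquad(\lambda H)_t\subset\lambda K_{\lambda^{-4/3}t}.
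$$
Letting $\lambda\to1$ proves (1).

(2) By (1), the number of nonempty layers is at least $(T-o(1))/h_n$. For the upper bound let $\epsilon>0$, and choose $t<T$ such that $K_t$ lies in an open square $S$ of side $2\epsilon$ with sides parallel to the axes. In coordinates centred at the centre of $S$, the square is contained in both of the models
$$
K^\pm=\{\pm\eta\ge\xi^2/\epsilon-2\epsilon\}.
$$
These translate in opposite directions with speed $(2/\epsilon)^{1/3}$, so they are disjoint at time $2\epsilon^{4/3}$.

For large $n$ the layer of $K$ with index $\lfloor t/h_n\rfloor$ lies in $S$. After a further $\lfloor2\epsilon^{4/3}/h_n\rfloor$ steps it lies in $S$ and in the corresponding layers of both $K^+$ and $K^-$. By Proposition~\ref{models} it is then empty for large $n$. So there are at most $(T+2\epsilon^{4/3})/h_n$ nonempty layers, and (2) follows since $\epsilon$ is arbitrary.\qed


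\end{document}
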